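\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Monotonicity of the Wasserstein Distance\\ in the Central Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\em Normalized sums of independent and identically distributed variables converge to their Gaussian limit in the quadratic Wasserstein distance. Schachermayer, Schmock and Teichmann, and also Villani, asked whether this convergence is monotone. We prove that it is, for every distribution on the real line with finite variance. More generally, the squared maximal covariance with a Gaussian satisfies the subset inequalities known for entropy power. The proof rests on a new variational formula for this covariance, whose optimizer is a change of variables determined by its own implied volatility. Schachermayer, Schmock and Teichmann also proposed replacing the Gaussian by a log-concave distribution. We show that this version is false in every dimension, and that the distance can grow by an arbitrarily large factor from two summands to three.}
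\end{abstract}

\section{Introduction}

The use of optimal transport to study the central limit theorem goes back to \citet{tanaka}, who showed that the squared Wasserstein distance $W_2^2$ is subadditive over sums of independent centered variables. Let $\mu$ be a centered distribution, let $\gamma$ be the Gaussian with the same variance, and let $\mu^{(n)}$ be the law of $(X_1+\cdots+X_n)/\sqrt n$ for independent $X_i\sim\mu$. Subadditivity gives $W_2(\mu^{(m)},\gamma)\le W_2(\mu^{(n)},\gamma)$ whenever $n$ divides $m$. This leads to short proofs of the central limit theorem \citep{villani03,johnson,chin}, and rates of convergence are by now well understood \citep{rio,bobkov,bonis}.

None of these results compares two summands with three. \citet[Problem 7.20]{villani03} asked whether $W_2(\mu^{(n)},\nu^{(n)})$ is nonincreasing in $n$ for any two centered laws. \citet{sst} found a counterexample with two lattice distributions, and they closed their note with two questions. The first, which they also credit to Villani, is whether $W_2(\mu^{(n)},\gamma)$ decreases monotonically for every centered $\mu$ on $\R^d$ with finite second moment. The second is whether monotonicity holds when $\nu$ is log-concave. To our knowledge both have remained open, even on the line and even for the step from $n=2$ to $n=3$.

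In this paper we answer the first question affirmatively on the line, with no assumption beyond a finite variance, and we answer the second negatively in every dimension. The positive result follows from an inequality for overlapping sums of independent variables, which need not have the same law. In dimension $d\ge2$ it gives monotonicity for product measures and, for all measures, in the sliced distance. We do not settle the first question for general measures in those dimensions.

Our result belongs to a line of work that began with the monotonicity of entropy, proved by \citet{abbn}. \citet{madiman} extended that theorem to arbitrary collections of subsets, and \citet{courtade} deduced it from the maximal correlation inequality of \citet{dks}. \citet{cfp} proved monotonicity of the Stein discrepancy, an upper bound on $W_2$. These arguments apply a ``variance drop'' inequality to a quadratic functional such as the Fisher information. We use the same inequality. The new work lies in finding a variance inside the Wasserstein distance to which it can be applied.

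Section \ref{sec:setup} fixes notation. Section \ref{sec:gauss} states the monotonicity theorem, interprets it, and presents the variational formula behind it. Section \ref{sec:lc} treats log-concave targets, and Section \ref{sec:disc} concludes. All proofs are in Appendix \ref{sec:proofs}.

\section{Setup \& Notation}\label{sec:setup}

Random variables are real valued and square integrable unless we say otherwise. We call a variable \emph{simple} if it takes finitely many values. We write $F_Y$, $Q_Y$ and $\V(Y)$ for the distribution function, quantile function and variance of $Y$. Throughout, $Z$ is standard Gaussian with density $\phi$ and distribution function $\Phi$. Define
\[
\Psi(v)=\E(v-Z)_+=\phi(v)+v\Phi(v),\qquad I(p)=\phi(\Phi^{-1}(p)),
\]
with $I(0)=I(1)=0$. Then $\Psi'=\Phi$, $I'=-\Phi^{-1}$, $I''=-1/I$, and
\begin{equation}\label{eq:legendre}
I(p)=\inf_{v\in\R}\{\Psi(v)-vp\},\qquad p\in[0,1].
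\end{equation}

The distance $W_2(\mu,\nu)$ is the infimum of $\{\E|X-Y|^2\}^{1/2}$ over all couplings of $X\sim\mu$ and $Y\sim\nu$. On the line it equals the $L^2(0,1)$ distance between the quantile functions \citep{vallender}. Expanding the square gives, for $s\ge0$,
\begin{equation}\label{eq:w2}
W_2^2\big(\mathrm{law}(Y),N(0,s^2)\big)=\E[Y^2]+s^2-2s\,C(Y),
\qquad C(Y):=\int_0^1Q_Y(u)\,\Phi^{-1}(u)\,du .
\end{equation}
Thus $C(Y)$ is the largest covariance that $Y$ can have with a standard Gaussian. It satisfies $C(cY+b)=c\,C(Y)$ for $c\ge 0$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{eq:lip}
|C(Y)-C(Y')|\le\{\E(Y-Y')^2\}^{1/2}.
\end{equation}
For simple $Y$, summation by parts gives
\begin{equation}\label{eq:CI}
C(Y)=\int_\R I(F_Y(y))\,dy .
\end{equation}
In particular $C\ge0$. Lastly, $D(Y)=2\V(Y)-2\sqrt{\V(Y)}\,C(Y)$ denotes the squared Wasserstein distance from $Y$ to the Gaussian with the same mean and variance.

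\section{Gaussian Targets}\label{sec:gauss}

We begin with the answer to the first question on the line.

\begin{theorem}[Monotonicity]\label{thm:mono}
Let $\mu$ be a centered probability measure on $\R$ with finite variance, and let $\gamma$ be any centered Gaussian measure on $\R$. Then
\[
W_2(\mu^{(n+1)},\gamma)\le W_2(\mu^{(n)},\gamma)\qquad\text{for all }n\ge1 .
\]
If $\gamma$ has the same variance as $\mu$, the sequence tends to zero.
\end{theorem}

Theorem \ref{thm:mono} needs no density. It applies to discrete laws, for which the relative entropy is infinite at every $n$. It is a special case of the next result, in which we write $S_A=\sum_{i\in A}X_i$ and $[n]=\{1,\dots,n\}$.

\begin{theorem}[Subset Inequality]\label{thm:subset}
Let $X_1,\dots,X_n$ be independent. Let $\beta_A\ge0$, for nonempty $A\subseteq[n]$, satisfy $\sum_{A\ni i}\beta_A\le1$ for every $i$. Then
\begin{equation}\label{eq:subset}
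C(S_{[n]})^2\ \ge\ \sum_A\beta_A\,C(S_A)^2 .
\end{equation}
If $\sum_{A\ni i}\beta_A=1$ for every $i$, then also $D(S_{[n]})\le\sum_A\beta_A D(S_A)$.
\end{theorem}

For a partition of $[n]$ into disjoint sets, this follows from Tanaka's subadditivity. In that case one couples each block with its own Gaussian and adds the Gaussians together. When the sets overlap, these Gaussians are dependent and their sum need not be Gaussian, so a different argument is required.

\subsection{Interpretation}

The functional $C(Y)$ is a linear functional of the quantile function. It is the analogue of the $L$-scale of \citet{hosking}, with the normal score $\Phi^{-1}(u)$ in place of $2u-1$. The ratio $C(Y)/\sqrt{\V(Y)}$ is the population correlation in a normal quantile plot, which is the quantity estimated by Wasserstein tests of normality \citep{delbarrio}. By Theorem \ref{thm:mono}, adding a summand never lowers this correlation. Inequality \eqref{eq:subset} has the form of the entropy power inequalities of \citet{madiman}, with $C^2$ in place of entropy power.

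Theorem \ref{thm:mono} also has consequences in continuous time and in higher dimensions.

\begin{corollary}[L\'evy Processes and Random Vectors]\label{cor}
\leavevmode
\begin{enumerate}
\item[$(i)$] If $(L_t)$ is a centered, square integrable, real L\'evy process, then $D(L_t/\sqrt t)$ is nonincreasing in $t>0$.
\item[$(ii)$] Let $\mu$ be a centered law on $\R^d$ with finite second moment, and let $\gamma$ be the centered Gaussian with the same covariance. The sliced and max-sliced quadratic Wasserstein distances between $\mu^{(n)}$ and $\gamma$ are nonincreasing in $n$. If $\mu$ is a product measure in some orthonormal basis, so is $W_2(\mu^{(n)},\gamma)$.
\end{enumerate}
\end{corollary}

\subsection{A Variational Formula}

To prove Theorem \ref{thm:subset}, we write $C(Y)$ as an infimum over increasing changes of variable $H$. The objective has three terms: a variance, a term linear in the law of $Y$, and a term concave in that law. The last one is built from
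\begin{equation}\label{eq:J}
J(a,p)=\sup_{v\in\R}\big\{I(p)+vp-\Psi(v)+a\,(p-\Phi(v))\big\},\qquad a\in\R,\quad p\in[0,1].
\end{equation}

\begin{lemma}[Concavity]\label{lem:J}
The function $J$ has the following properties.
\begin{enumerate}
\item[$(i)$] $0\le J(a,p)\le|a|$, and $J(ta,p)\le tJ(a,p)$ for $t\in[0,1]$.
\item[$(ii)$] If $0<p<1$, the equation $p=\Phi(v)+a\phi(v)$ has exactly one solution $v$, and this solution attains the supremum in \eqref{eq:J}.
\item[$(iii)$] For each $a$, the map $p\mapsto J(a,p)$ is concave on $[0,1]$.
\end{enumerate}
\end{lemma}

Part $(iii)$ is the essential one. As a function of $p$, $J$ is the concave function $I$ plus a convex function, and the lemma says that the concave part always dominates.

Let $\mathcal H$ be the class of $H\in C^1(\R)$ for which $\sigma=1/H'$ is positive, Lipschitz, constant near $-\infty$, and constant near $+\infty$. For such $H$ put $a=\sigma\sigma'=(\sigma^2/2)'$. This is defined almost everywhere, bounded, and zero outside a compact set. Define
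\[
\mathcal J(Y,H)=\frac12\V(H(Y))+\mathcal R(Y,H),\qquad
\mathcal R(Y,H)=\frac12\E[\sigma(Y)^2]+\int_\R J(a(y),F_Y(y))\,dy .
\]
A change of variable for a sum gives an upper bound on $C$ for each of its summands.

\begin{proposition}[Removing a Summand]\label{prop:upper}
Let $S$ and $X$ be independent and simple, let $Y=S+X$, and let $H\in\mathcal H$. Then for every $t\in(0,1]$,
\[
C(S)\le\frac1{2t}\,\V\big(\E[H(Y)\mid S]\big)+t\,\mathcal R(Y,H).
\]
\end{proposition}

Taking $X=0$ and $t=1$ gives $C(Y)\le\mathcal J(Y,H)$. This bound is sharp for every simple $Y$.

\begin{proposition}[Variational Formula]\label{prop:var}
If $Y$ is simple and not constant, then $C(Y)=\inf_{H\in\mathcal H}\mathcal J(Y,H)$.
\end{proposition}

The optimal $H$ is easiest to describe in the language of option pricing. The \emph{Bachelier implied volatility} of a centered variable $K$ at strike $k$ is the number $\varsigma(k)\ge0$ such that
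\begin{equation}\label{eq:iv}
\E(k-K)_+=\E(k-\varsigma(k)Z)_+ .
\end{equation}
We choose $H$ so that $1/H'(y)$ is the implied volatility of $K=H(Y)$ at strike $H(y)$. For example, if $Y\sim N(0,s^2)$, then $H(y)=y/\sqrt s$ has this property, and $\mathcal J(Y,H)=s=C(Y)$. In general the condition is a fixed point equation, which we solve by a topological argument. Two ingredients are familiar in finance. One is to recover the distribution function by differentiating option prices in the strike \citep{breeden}. The other is the normalized strike $k/\varsigma(k)$, whose Black--Scholes version was studied by \citet{fukasawa}.

\section{Log-Concave Targets}\label{sec:lc}

We now turn to the second question of \citet{sst}. Log-concavity excludes the lattice structure on which their example relies, but it does not restore monotonicity.

\begin{theorem}[Failure Under Log-Concavity]\label{thm:lc}
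For every $d\ge1$ and $M>0$ there are symmetric probability densities $\mu$ and $\nu$ on $\R^d$, with equal and finite covariances and with $\nu$ log-concave, such that
\[
W_2(\mu^{(3)},\nu^{(3)})>M\,W_2(\mu^{(2)},\nu^{(2)}).
\]
\end{theorem}

The construction adapts the classical observation that distinct characteristic functions can have the same square \citep[Chapter XV]{feller}. We choose $\nu$ so that its characteristic function has zeros of high order, and we obtain $\mu$ by approximately reversing the sign at these zeros. The reversal almost cancels in the square and survives in the cube.

\section{Discussion and Conclusion}\label{sec:disc}

We have shown that the central limit theorem on the line is monotone in $W_2$, as it is in relative entropy, and that the Gaussian target cannot be replaced by an arbitrary log-concave one. This settles both questions of \citet{sst} in dimension one, and the second in all dimensions.

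The main limitation is the first question for non-product measures on $\R^d$ with $d\ge2$. Our argument uses the representation \eqref{eq:CI} through the distribution function, and we know of no substitute for it there. The variance drop inequality does hold for vector-valued functions, so multivariate versions of Propositions \ref{prop:upper} and \ref{prop:var} would suffice. We have also not characterized the cases of equality in Theorem \ref{thm:subset}.

\appendix
\begin{center}
{\large\bf SUPPLEMENTARY MATERIAL}
\end{center}

\section{Proofs}\label{sec:proofs}

We prove the auxiliary results first. For $k\in\R$ and $\sigma\ge0$, let
\[
\Pi(k,\sigma)=\E(k-\sigma Z)_+,\qquad U(k,\sigma)=\tfrac12\E(k-\sigma Z)_+^2 .
\]
Both functions are continuous. For $\sigma>0$ we have $\Pi(k,\sigma)=\sigma\Psi(k/\sigma)$ and
\begin{equation}\label{eq:derivs}
\partial_\sigma\Pi=\phi(k/\sigma)>0,\qquad \partial_kU=\Pi,\qquad
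\partial_\sigma U=-\E[Z(k-\sigma Z)_+]=\sigma\,\Phi(k/\sigma),
\end{equation}
where the last equality is Gaussian integration by parts.

\subsection{Proof of Lemma \ref{lem:J}}

\begin{proof}
$(i)$ By \eqref{eq:legendre}, $I(p)+vp-\Psi(v)\le0$, so $J(a,p)\le|a|$. Letting $v\to\Phi^{-1}(p)\in[-\infty,\infty]$ in \eqref{eq:J} shows that $J(a,p)\ge0$. In particular $J(0,p)=0$. Since $J(\cdot,p)$ is a supremum of affine functions, it is convex, and hence $J(ta,p)\le tJ(a,p)$ for $t\in[0,1]$.

$(ii)$ Put $\Theta(v)=\Phi(v)+a\phi(v)$. It tends to $0$ at $-\infty$ and to $1$ at $+\infty$, so $\Theta(v)=p$ has a solution. At any solution, \eqref{eq:legendre} gives
\begin{equation}\label{eq:theta}
\Theta'(v)=\phi(v)(1-av)=\Psi(v)-vp\ \ge\ I(p)>0 .
\end{equation}
Every crossing of the level $p$ is therefore strictly upward, so there is only one. The expression in braces in \eqref{eq:J} has $v$-derivative $p-\Theta(v)$, which is positive before this crossing and negative after it.

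$(iii)$ By \eqref{eq:theta} and the implicit function theorem, the solution $v(p)$ is smooth on $(0,1)$, with $v'(p)=1/\Theta'(v(p))\le1/I(p)$. Since $v(p)$ is a critical point, $\partial_pJ=I'(p)+v(p)+a$. Thus
\[
\partial_p^2J(a,p)=-\frac1{I(p)}+v'(p)\le0\qquad\text{on }(0,1).
\]
As a supremum of continuous functions, $J$ is lower semicontinuous. Its values at $p=0$ and $p=1$ are therefore at most the one-sided limits, and concavity extends to $[0,1]$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}

\begin{proof}
Adding a constant to $H$ changes neither side, so assume $\E H(Y)=0$. Write $G=F_S$ and
\[
k(s)=\frac1t\,\E H(s+X),\qquad \sigma_X=\sigma(s+X),\qquad a_X=a(s+X),\qquad v_X=\frac{k(s)}{\sigma_X}.
\]
Here $s\in\R$ is fixed, and expectations over $X$ are finite sums. Since $H'=1/\sigma$, we have
\begin{equation}\label{eq:kprime}
\E[1/\sigma_X]=t\,k'(s),\qquad \E[v_X]=t\,k(s)k'(s).
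\end{equation}
Apply the definition \eqref{eq:J} of $J(ta_X,G(s))$ with the test point $v=v_X$, and then Lemma \ref{lem:J}$(i)$. For almost every $s$ this gives
\begin{equation}\label{eq:pointwise}
I(G(s))\le\Psi(v_X)+t\,a_X\Phi(v_X)-G(s)\,(v_X+t\,a_X)+t\,J(a_X,G(s)).
\end{equation}

Next, we average over $X$. We have $\Psi(v_X)=\Pi(k(s),\sigma_X)/\sigma_X$. By \eqref{eq:derivs}, $\Pi(k(s),\sigma)$ is increasing in $\sigma$, whereas $1/\sigma$ is decreasing. Chebyshev's association inequality and \eqref{eq:kprime} therefore yield
\[
\E\Psi(v_X)\le\E[\Pi(k(s),\sigma_X)]\;\E[1/\sigma_X]=t\,k'(s)\,\E[\Pi(k(s),\sigma_X)].
\]
Define the locally Lipschitz functions
\[
\bar U(s)=\E\,U(k(s),\sigma(s+X)),\qquad M(s)=\tfrac12k(s)^2+\tfrac12\E[\sigma(s+X)^2].
\]
By \eqref{eq:derivs} and $a=\sigma\sigma'$, their derivatives are
\[
\bar U'=k'\,\E[\Pi(k,\sigma_X)]+\E[a_X\Phi(v_X)],\qquad M'=kk'+\E[a_X]
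\]
almost everywhere. The expectation of \eqref{eq:pointwise} thus becomes
\begin{equation}\label{eq:averaged}
I(G(s))\le t\,\big\{\bar U'(s)-G(s)M'(s)+\E J(a(s+X),G(s))\big\}.
\end{equation}

We now integrate over $[-L,L]$, where $L$ is so large that $|S|<L$. By Fubini's theorem, $\int_{-L}^LGM'=M(L)-\E M(S)$, so
\[
\int_{-L}^L(\bar U'-GM')\,ds=\E M(S)+\{\bar U(L)-M(L)\}-\bar U(-L).
\]
The function $\sigma$ is bounded, so $k(\pm L)\to\pm\infty$ as $L\to\infty$. It follows that $\bar U(-L)\to0$. The identity $U(k,\sigma)-\frac12(k^2+\sigma^2)=-U(-k,\sigma)$ shows that $\bar U(L)-M(L)\to0$ as well. Moreover, by independence and $\E H(Y)=0$,
\[
\E M(S)=\frac1{2t^2}\,\V\big(\E[H(Y)\mid S]\big)+\frac12\E[\sigma(Y)^2].
\]
For the last term in \eqref{eq:averaged}, substitute $y=s+X$ for each value of $X$. Since $\E G(y-X)=F_Y(y)$, Lemma \ref{lem:J}$(iii)$ and Jensen's inequality give
\[
\int_\R\E J(a(s+X),G(s))\,ds=\int_\R\E J(a(y),G(y-X))\,dy\le\int_\R J(a(y),F_Y(y))\,dy .
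\]
These integrals are finite because $0\le J\le|a|$. The left side of \eqref{eq:averaged} integrates to $C(S)$ by \eqref{eq:CI}, and the proposition follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:var}}

\begin{proof}
Proposition \ref{prop:upper} gives $C(Y)\le\mathcal J(Y,H)$ for all $H\in\mathcal H$, so it suffices to construct a minimizing sequence. Let $Y$ take the values $y_1<\cdots<y_N$ with probabilities $p_i>0$, where $N\ge2$, and put $\tau_i=y_{i+1}-y_i$.

\medskip\noindent\emph{Step 1: the fixed point.}
For a nonzero $\delta\in[0,\infty)^{N-1}$, define $h_1\le\cdots\le h_N$ by $h_{i+1}-h_i=\delta_i$ and $\sum_ip_ih_i=0$. Then $h_1<0<h_N$. Let $K$ have law $\sum_ip_i\,\mathrm{Dirac}(h_i)$. By Jensen's inequality $\E(k-K)_+\ge k_+$, with strict inequality exactly when $h_1<k<h_N$.

The function $\Pi(k,\sigma)$ is jointly continuous, and it increases strictly from $k_+$ to $\infty$ as $\sigma$ runs over $[0,\infty)$. Hence \eqref{eq:iv} has a unique solution $\varsigma(k)$, which is jointly continuous in $(k,\delta)$ and is positive exactly on $(h_1,h_N)$. Set
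\[
T_i(\delta)=\int_{h_i}^{h_{i+1}}\varsigma(k)\,dk,\qquad i=1,\dots,N-1 .
\]
Each $T_i$ is continuous, and $T_i(\delta)>0$ if and only if $\delta_i>0$. Multiplying $k$ and $\delta$ by $\lambda>0$ multiplies $\varsigma$ by $\lambda$, so $T_i(\lambda\delta)=\lambda^2T_i(\delta)$.

We use the lemma of \citet{kkm}: if $A_1,\dots,A_{N-1}$ are closed subsets of the simplex $\{\delta\ge0:\sum_i\delta_i=1\}$, and every $\delta$ lies in some $A_i$ with $\delta_i>0$, then the $A_i$ have a common point. The sets
\[
A_i=\Big\{\delta:\ T_i(\delta)/\tau_i=\max_j T_j(\delta)/\tau_j\Big\}
\]
satisfy this hypothesis, because the maximum is positive. At a common point all the ratios $T_i(\delta)/\tau_i$ are equal and positive. After rescaling we obtain $\delta$ with $T_i(\delta)=\tau_i$ for all $i$.

Fix this $\delta$. The map $k\mapsto y_1+\int_{h_1}^k\varsigma$ is an increasing homeomorphism from $[h_1,h_N]$ onto $[y_1,y_N]$ that sends $h_i$ to $y_i$. Let $H$ be its inverse, and let $\sigma=\varsigma\circ H$. Then $H(Y)$ has the law of $K$, and $H'=1/\sigma$ on $(y_1,y_N)$. Also $\sigma$ is continuous on $[y_1,y_N]$ and vanishes at the two endpoints.

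\medskip\noindent\emph{Step 2: equality.}
The function $k\mapsto\E(k-K)_+$ is piecewise linear with derivative $F_K$. By \eqref{eq:derivs} and the implicit function theorem, $\varsigma$ is locally Lipschitz on $(h_1,h_N)$ and smooth away from the points $h_i$. Differentiating \eqref{eq:iv} gives
\[
F_K(k)=\Phi\big(k/\varsigma(k)\big)+\varsigma'(k)\,\phi\big(k/\varsigma(k)\big).
\]
Put $k=H(y)$ and $v(y)=H(y)/\sigma(y)$, and write $F=F_Y$. Since $a=\sigma\sigma'=\varsigma'\circ H$, we obtain $F=\Phi(v)+a\phi(v)$ on each interval $(y_i,y_{i+1})$. On these intervals $0<F<1$, so by Lemma \ref{lem:J}$(ii)$ the point $v(y)$ attains the supremum defining $J(a(y),F(y))$. With $M=\frac12(H^2+\sigma^2)$, for which $M'=v+a$, this says that
\begin{equation}\label{eq:equality}
I(F)=\Psi(v)+a\Phi(v)-F\,(v+a)+J(a,F)=\frac{d}{dy}U(H,\sigma)-FM'+J(a,F).
\end{equation}

Integrate \eqref{eq:equality} over $\Lambda_\epsilon=[y_1+\epsilon,y_N-\epsilon]$ and let $\epsilon\to0$. The first term on the right contributes $U(h_N,0)-U(h_1,0)=h_N^2/2=M(y_N)$. Since $F$ is constant between consecutive $y_i$ and $M$ is continuous,
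\[
\int_{\Lambda_\epsilon}FM'\,dy\longrightarrow\sum_{i=1}^{N-1}F(y_i)\{M(y_{i+1})-M(y_i)\}=M(y_N)-\E M(Y).
\]
Using \eqref{eq:CI} and $\E H(Y)=0$, we conclude that
\begin{equation}\label{eq:attain}
C(Y)=\frac12\V(H(Y))+\frac12\E[\sigma(Y)^2]+\lim_{\epsilon\to0}\int_{\Lambda_\epsilon}J(a,F)\,dy .
\end{equation}

\medskip\noindent\emph{Step 3: approximation in $\mathcal H$.}
Let $H_\epsilon$ agree with $H$ on $\Lambda_\epsilon$ and follow the tangent lines at the endpoints of $\Lambda_\epsilon$ outside it. Then $H_\epsilon\in\mathcal H$. The associated function $a_\epsilon$ equals $a$ on $\Lambda_\epsilon$ and vanishes elsewhere. As $J(0,\cdot)=0$, the integral in $\mathcal R(Y,H_\epsilon)$ equals $\int_{\Lambda_\epsilon}J(a,F)\,dy$. By continuity of $\sigma$, we have $1/H_\epsilon'(y_i)\to\sigma(y_i)$ for every $i$.

Finally, $H$ is bounded, so $H'(y_1+\epsilon)+H'(y_N-\epsilon)$ is integrable in $\epsilon$ near $0$. Hence $\epsilon\,\{H'(y_1+\epsilon)+H'(y_N-\epsilon)\}\to0$ along some sequence $\epsilon\to0$. Along this sequence $H_\epsilon(y_i)\to H(y_i)$ for every $i$, including $i=1$ and $i=N$. By \eqref{eq:attain}, $\mathcal J(Y,H_\epsilon)\to C(Y)$.
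\end{proof}

\subsection{Proof of Theorem \ref{thm:subset}}

\begin{proof}
Each $X_i$ is an $L^2$ limit of simple functions of $X_i$, and these approximations remain independent. By \eqref{eq:lip} we may therefore assume that all $X_i$ are simple. Let $Y=S_{[n]}$. If $Y$ is constant, so is every $X_i$, and there is nothing to prove. Otherwise, fix $H\in\mathcal H$ and set
\[
V=\V(H(Y))>0,\qquad \rho_A=\Big\{\frac{\V(\E[H(Y)\mid S_A])}{V}\Big\}^{1/2}\in[0,1].
\]
Apply Proposition \ref{prop:upper} with $S=S_A$, $X=Y-S_A$ and $t=\rho_A$, or let $t\to0$ if $\rho_A=0$. This gives
\begin{equation}\label{eq:rho}
C(S_A)\le\rho_A\big\{\tfrac12V+\mathcal R(Y,H)\big\}=\rho_A\,\mathcal J(Y,H).
\end{equation}

Next we use the variance drop inequality of \citet{abbn} and \citet{madiman}, whose short proof we recall. Let $H(Y)=\sum_{B\subseteq[n]}f_B$ be the orthogonal decomposition of \citet{hoeffding} and \citet{efron}, for which $\E[H(Y)\mid X_i,\,i\in A]=\sum_{B\subseteq A}f_B$. By independence this conditional expectation is a function of $S_A$, so it equals $\E[H(Y)\mid S_A]$. Every nonempty $B$ satisfies $\sum_{A\supseteq B}\beta_A\le1$. Therefore
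\[
V\sum_A\beta_A\rho_A^2=\sum_{B\ne\emptyset}\E[f_B^2]\sum_{A\supseteq B}\beta_A\le\sum_{B\ne\emptyset}\E[f_B^2]=V .
\]
Together with \eqref{eq:rho}, this shows that $\sum_A\beta_AC(S_A)^2\le\mathcal J(Y,H)^2$. Taking the infimum over $H$ and applying Proposition \ref{prop:var} proves \eqref{eq:subset}.

For the second claim, let $s_A$ and $s$ be the standard deviations of $S_A$ and $Y$. If $\sum_{A\ni i}\beta_A=1$ for all $i$, then $\sum_A\beta_As_A^2=s^2$. The Cauchy--Schwarz inequality and \eqref{eq:subset} give $\sum_A\beta_As_AC(S_A)\le s\,C(Y)$. Hence $\sum_A\beta_AD(S_A)\ge2s^2-2s\,C(Y)=D(Y)$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:mono} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
Apply \eqref{eq:subset} to $n+1$ independent variables with law $\mu$, with $\beta_A=1/n$ when $|A|=n$ and $\beta_A=0$ otherwise. This gives $C(S_{[n+1]})^2\ge\frac{n+1}{n}\,C(S_{[n]})^2$, so $C(S_{[n]}/\sqrt n)$ is nondecreasing in $n$. The second moment of $S_{[n]}/\sqrt n$ does not depend on $n$, so monotonicity follows from \eqref{eq:w2}. The limit follows from the central limit theorem, since weak convergence together with convergence of second moments implies convergence in $W_2$ \citep[Theorem 7.12]{villani03}.
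\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $(i)$, apply Theorem \ref{thm:mono} to the increments of $L$ over intervals of a common length. This compares any two times with rational ratio. The general case follows because $t\mapsto L_t$ is continuous in $L^2$.

For $(ii)$, let $\mu_\theta$ denote the image of $\mu$ under $x\mapsto\langle\theta,x\rangle$. The squared sliced and max-sliced distances are the average and the supremum of $W_2^2((\mu_\theta)^{(n)},\gamma_\theta)$ over unit vectors $\theta$. For a product measure, $W_2^2(\mu^{(n)},\gamma)$ is the sum of the same quantity over the basis vectors. Each term is nonincreasing by Theorem \ref{thm:mono}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lc}}

\begin{proof}
Taking the product of both measures with a standard Gaussian on $\R^{d-1}$ changes neither distance, so assume $d=1$. We write $\widehat f(t)=\int e^{itx}f(x)\,dx$. Let $r\ge3$ be a large integer, and put $N=r^2$ and $L=3r^2$. All implied constants below are absolute.

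\medskip\noindent\emph{Step 1: the construction.}
Let $b$ be the density of a sum of $r$ independent uniform variables on $[-1,1]$, and let $\ell(x)=e^{-|x|/L}/(2L)$. The density $\nu=b*\ell$ is symmetric, and it is log-concave as a convolution of log-concave densities. We have
\[
\widehat b(t)=\Big(\frac{\sin t}{t}\Big)^r,\qquad \widehat\nu(t)=\frac{\widehat b(t)}{1+L^2t^2}.
\]
Define
\[
P(x)=\frac{\int_0^x(1-s^2)^N\,ds}{\int_0^1(1-s^2)^N\,ds},\qquad m(t)=P(\cos(t/2)).
\]
The polynomial $P$ is odd and has degree $2N+1$. For $x,s\ge0$ with $x+s\le1$ we have $0\le1-(x+s)^2\le(1-x^2)(1-s^2)$. Raising this to the power $N$ and integrating in $s$ gives
\begin{equation}\label{eq:P}
0\le1-P(x)\le(1-x^2)^N,\qquad 0\le x\le1 .
\end{equation}
The function $m$ is the Fourier transform of a symmetric signed measure supported in $[-N-\frac12,N+\frac12]$. Define even continuous functions $u$ and $w$ by
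\[
\widehat u=\widehat b\,(m-1),\qquad \widehat w=\widehat b^{\,2}\,(m^2-1).
\]
Both are supported in $[-L,L]$, since $2r+2N+1\le L$. Finally, let $\mu=(b+u)*\ell$. Then $\widehat\mu=m\,\widehat\nu$ and $\mu^{*2}-\nu^{*2}=w*\ell*\ell$.

\medskip\noindent\emph{Step 2: $u$ and $w$ are small.}
Put $x=|\cos(t/2)|$, so that $|\sin t/t|\le x\min(1,2/|t|)$. For $j>0$ we have $x^{2j}(1-x^2)^N\le x^{2j}e^{-Nx^2}\le(j/N)^j$. By \eqref{eq:P}, $0\le1-m^2\le2(1-x^2)^N$, and so
\[
|\widehat w(t)|\le2\,r^{-r}\min(1,4/t^2).
\]
For $|t|\le\pi$ we have $\cos(t/2)\ge0$, so $|\widehat u(t)|\le x^r(1-x^2)^N\le r^{-r/2}$. For $|t|>\pi$ we have $|\widehat u(t)|\le2|t|^{-r}$. Fourier inversion bounds the supremum norms of $u$ and $w$, and their supports have length at most $2L$. Therefore
\[
\|u\|_1=O(r^2\pi^{-r}),\qquad \|w\|_1=O(r^{2-r}).
\]

\medskip\noindent\emph{Step 3: $\mu$ is a density.}
For $|y|\le L$ we have $e^{-1}\le\ell(x-y)/\ell(x)\le e$. Thus $\mu\ge(e^{-1}-e\|u\|_1)\,\ell>0$ for large $r$. By \eqref{eq:P}, $m(t)=1+O(t^{2N})$ as $t\to0$. Hence $\mu$ is a symmetric probability density with the same variance as $\nu$.

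\medskip\noindent\emph{Step 4: the two distances.}
Any probability densities $f$ and $g$ satisfy $W_2^2(f,g)\le2\int x^2|f-g|\,dx$ \citep[Theorem 6.15]{villani09}. Since $\ell*\ell$ is centered with variance $4L^2$,
\[
W_2^2(\mu^{*2},\nu^{*2})\le2\int|w(y)|\,(y^2+4L^2)\,dy\le10L^2\|w\|_1=O(r^{6-r}).
\]
For the lower bound take $t_0=3\pi/2<5$. Then $m(t_0)\le0$ and $|\widehat\nu(t_0)|=t_0^{-r}/(1+L^2t_0^2)$. Since $x\mapsto e^{it_0x}$ is $t_0$-Lipschitz,
\[
W_2(\mu^{*3},\nu^{*3})\ge\frac{|\widehat\nu(t_0)|^3\,(1-m(t_0)^3)}{t_0}\ge c\,r^{-12}\,5^{-3r}
\]
for an absolute constant $c>0$. The first distance decays faster than any exponential in $r$, and the second does not. Normalizing the sums divides them by $\sqrt2$ and $\sqrt3$, so the theorem follows by taking $r$ large.
\end{proof}

\end{document}
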